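\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{mathtools,amssymb,amsthm,enumitem,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbf{P}}
\DeclareMathOperator{\E}{\mathbf{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{\textbf{Phase transition for the approximation of\\ high-dimensional convex bodies by polytopes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

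\begin{document}
\maketitle

\begin{abstract}
\noindent
A convex body in $\R^d$ is to be approximated by a polytope with at most $N$ facets, in arbitrary position, the error being the relative volume of the symmetric difference. We prove that the worst-case error equals $\min\{1,\sqrt d\,N^{-2/(d-1)}\}$ up to absolute constants. The threshold for approximating all convex bodies is therefore $d^{d/4}$, up to an exponential factor. For the Gaussian measure we show that $2^{\Theta(d)}$ half-spaces are necessary and sufficient to approximate every convex set with a small fixed error, which closes the gap left by De, Nadimpalli and Servedio.

\bigskip
\noindent\textbf{Keywords}. Approximation by polytopes, Gaussian measure, phase transition, random polytopes, symmetric difference.

\noindent\textbf{MSC 2020}. Primary 52A27; Secondary 52A22, 52A23, 60D05.
\end{abstract}

\section{Introduction}
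The role of the dimension in the approximation of convex bodies by polytopes has been the subject of much recent work, among which \cite{DNS,GHK,HK,Kur,LSW,NNR}. The role of the number of faces is classical, see \cite{BI,Dud,GMR,Lud}. For a convex body $K\subset\R^d$ and an integer $N>d$, consider
\begin{equation}\label{eq:def}
\delta_N(K)\coloneq\inf_P\frac{\vol_d(K\triangle P)}{\vol_d(K)},\qquad \Delta_{N,d}\coloneq\sup_K\delta_N(K),
\end{equation}
where $P$ ranges over all polytopes with at most $N$ facets. No inclusion between $K$ and $P$ is required. Two questions about the numbers $\Delta_{N,d}\in[0,1]$ suggest themselves.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} How fast must $N=N(d)$ grow for $\Delta_{N,d}$ to tend to $0$?
\item\label{Q2} Past this threshold, what is the order of $\Delta_{N,d}$, jointly in $N$ and $d$?
\end{enumerate}

The theorem of Nasz\'odi, Nazarov and Ryabogin \cite{NNR} implies $\Delta_{N,d}\le Cd\,N^{-2/(d-1)}$. The same bound for polytopes with $N$ vertices is due to Gordon, Meyer and Reisner \cite{GMR}. For circumscribed polytopes the factor $d$ is needed already for the Euclidean ball $\mathbb B^d$, see \cite{HK}. In arbitrary position the ball behaves much better. Ludwig, Sch\"utt and Werner \cite{LSW} proved the lower bound, and Kur \cite{Kur} the upper bound, in
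\begin{equation}\label{eq:ball}
cN^{-2/(d-1)}\le\delta_N(\mathbb B^d)\le CN^{-2/(d-1)},\qquad N\ge10^d .
\end{equation}
By Ludwig's asymptotic formula \cite{Lud} and the affine isoperimetric inequality, no fixed smooth body is worse than the ball as $N\to\infty$. This limit is not uniform in the body. Indeed, for polytopes with $N$ vertices, Gorodzha, Hoehner and Kur \cite{GHK} recently found the sharp rate for the ball and disproved an extremality principle of the type of Macbeath \cite{Mac}. To our knowledge, the estimates above are the best available for $\Delta_{N,d}$. They differ by a factor $d$, and leave the threshold in \ref{Q1} anywhere between $C^d$ and $d^{d/2}$.

De, Nadimpalli and Servedio \cite{DNS} studied the same problem for the standard Gaussian measure. For a fixed small error they proved that $2^{O(d\log d)}$ half-spaces suffice for every convex set and that a ball needs $2^{\Theta(\sqrt d)}$ of them. They left the worst case open.

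We answer \ref{Q1} and \ref{Q2} by showing that neither of the known bounds is sharp: up to absolute constants,
\[
\Delta_{N,d}\asymp\min\bigl\{1,\sqrt d\,N^{-2/(d-1)}\bigr\}.
\]
In the Gaussian problem the answer is $2^{\Theta(d)}$.

Our questions are modelled on the analysis of beta polytopes by Bonnet, Kabluchko and Turchi \cite{BKT}. They take the mean number of random points in a cap as the basic variable. Probabilities then become exponentials of this variable, and the concentration of a Gamma distribution with shape parameter $d+1$ locates the transition. A similar exponential appears for our random half-spaces. A point survives with probability $e^{-\Lambda}$, where $\Lambda$ is the mean number of half-spaces that exclude it. A general body has no symmetry that would make $\Lambda$ constant along its boundary. We construct an intensity for which $\log\Lambda$ fluctuates there only by $O(\sqrt d)$. This bound rests on the concentration of information for log-concave densities, due to Bobkov and Madiman \cite{BM}. Random half-spaces were used for rotationally invariant problems in \cite{DNS,Kur,Naz}, and the idea of balancing the inner and the outer error of a random polytope goes back to \cite{LSW}. The matching lower bound comes from a random perturbation of an ellipsoid.

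Section~\ref{sec:prelim} lists the known results that we use. The theorems and their corollaries are stated in Section~\ref{sec:result} and proved in Section~\ref{sec:proofs}. One estimate on Gaussian fields is deferred to the appendix.

\section{Notation and preliminaries}\label{sec:prelim}
The letters $c,C$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\kappa_n$ for the volume of $\mathbb B^n$ and $\gamma_n$ for the standard Gaussian measure. The operator and Hilbert--Schmidt norms are $\norm\cdot$ and $\norm\cdot_{\mathrm{HS}}$. A probability measure and its density are denoted by the same letter. For a random variable $Y$, we write $\norm Y_p$ for its $L^p$ norm and set
\[
\norm Y_\psi\coloneq\inf\{t>0:\E e^{|Y|/t}\le2\}.
\]
This is a norm, conditional expectations do not increase it, and $\norm Y_{16}\le C\norm Y_\psi$.

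\begin{theorem}[{\cite[Theorem 1.1]{BM}}]\label{thm:BM}
If $X$ has a log-concave density $\rho$ on $\R^n$, then $\norm{\log\rho(X)-\E\log\rho(X)}_\psi\le C\sqrt n$.
\end{theorem}

\begin{theorem}[\cite{NNR}]\label{thm:NNR}
If a convex body $K\subset\R^d$ has its centroid at the origin and $0<\epsilon<1/2$, then $(1-\epsilon)K\subset P\subset K$ for some polytope $P$ with at most $C^d\epsilon^{-(d-1)/2}$ vertices.
\end{theorem}

\begin{theorem}[{\cite[Chapter 7]{Pis}}]\label{thm:Pisier}
For every origin-symmetric convex body $K\subset\R^n$ there is a centred ellipsoid $\mathcal E$ such that $K$ is covered by $e^{Cn}$ translates of $\mathcal E$ and, for all $t\ge1$, $\mathcal E$ is covered by $e^{Cn/t}$ translates of $tK$.
\end{theorem}

If $K\subset\R^n$ has its centroid at the origin then, by \cite{MP},
\begin{equation}\label{eq:MP}
\vol_n(K\cap-K)\ge2^{-n}\vol_n(K).
\end{equation}
If $X$ has a log-concave density $\rho$ on $\R^n$, integrating $\rho(\frac{x+y}2)\ge\sqrt{\rho(x)\rho(y)}$ over $x$ gives $\E\sqrt{\sup\rho/\rho(X)}\le2^n$. Therefore
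\begin{equation}\label{eq:mode}
\P\bigl(\rho(X)<e^{-3n}\sup\rho\bigr)\le e^{-n/2}.
\end{equation}
We also use Pr\'ekopa's theorem \cite{Pre}, the Gaussian inequalities of Borell, Dudley and Sudakov \cite{LT}, and the following form of Gaussian concentration \cite{Mau}:
\begin{equation}\label{eq:conc}
\gamma_k(S)\bigl(1-\gamma_k(S+t\mathbb B^k)\bigr)\le e^{-t^2/4}.
\end{equation}

\section{The main results and related corollaries}\label{sec:result}
\begin{theorem}\label{thm:main}
For all $d\ge2$ and $N>d$,
\[
c\min\bigl\{1,\sqrt d\,N^{-2/(d-1)}\bigr\}\le\Delta_{N,d}\le C\min\bigl\{1,\sqrt d\,N^{-2/(d-1)}\bigr\}.
\]
\end{theorem}

Let $\Delta^\gamma_{N,d}\coloneq\sup_K\inf_P\gamma_d(K\triangle P)$, where $K$ ranges over the convex subsets of $\R^d$ and $P$ over the intersections of at most $N$ half-spaces.

\begin{theorem}\label{thm:gauss}
For all $d\ge2$ and $d<N\le e^{d(d-1)}$,
\[
cN^{-2/(d-1)}\le\Delta^\gamma_{N,d}\le CN^{-2/(d-1)}.
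\]
The lower bound holds for all $N>d$.
\end{theorem}

The two thresholds can be read off from these estimates.

\begin{corollary}\label{cor:threshold}
As $d\to\infty$, we have $\Delta_{N,d}\to0$ if and only if $N^{2/(d-1)}/\sqrt d\to\infty$. For every sufficiently small fixed $\epsilon>0$, the least $N$ with $\Delta_{N,d}\le\epsilon$ is $\exp(\frac d4\log d+O(d))$, and the least $N$ with $\Delta^\gamma_{N,d}\le\epsilon$ is $2^{\Theta(d)}$.
\end{corollary}

Moreover, the ball is far from being the worst body, however large $N$ is.

\begin{corollary}\label{cor:ball}
For every $N\ge\max\{10^d,d^{d/4}\}$ there is a convex body $K\subset\R^d$ such that $\delta_N(K)\ge c\sqrt d\,\delta_N(\mathbb B^d)$.
\end{corollary}

\begin{remark}
The body in Corollary~\ref{cor:ball} depends on $N$, so there is no conflict with the asymptotic formula of \cite{Lud}.
\end{remark}

\section{Proofs}\label{sec:proofs}
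The upper and the lower bounds both rest on the following lemma. It replaces a maximum of affine functions by a sum of exponentials, with an error that does not depend on the number of functions.

\begin{lemma}\label{lem:flow}
Let $X$ have a log-concave density $\mu$ on $\R^n$, let $f$ be the maximum of affine functions $\ell_1,\dots,\ell_M$ with gradients $u_1,\dots,u_M$, and let $\beta>0$. There are weights $w_i>0$ such that
\[
F(x)\coloneq\frac1\beta\log\sum_iw_ie^{\beta\ip{u_i}x}\qquad\text{satisfies}\qquad\norm{F(X)-f(X)}_\psi\le\frac{C\sqrt n}\beta .
\]
\end{lemma}

\begin{proof}
For $\tau>0$ and $s\in\R^M$ put
\[
F_{\tau,s}=\tau\log\sum_ie^{(\ell_i+s_i)/\tau},\qquad p_i=e^{(\ell_i+s_i-F_{\tau,s})/\tau}.
\]
Given $X$, let $I$ equal $i$ with probability $p_i(X)$. Since $F_{\tau,s}$ is convex, the conditional density $\rho_i=p_i\mu/\P(I=i)$ of $X$ given $I=i$ is log-concave. We have
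\[
\begin{split}
Y&\coloneq\log p_I(X)-\E[\log p_I(X)\mid I]\\
&\phantom{:}=\bigl(\log\rho_I(X)-\E[\log\rho_I(X)\mid I]\bigr)-\bigl(\log\mu(X)-\E[\log\mu(X)\mid I]\bigr).
\end{split}
\]
Theorem~\ref{thm:BM}, applied to each $\rho_i$ and to $\mu$, gives $\norm Y_\psi\le C\sqrt n$ for all $\tau$ and $s$.

Fix $\tau_0\in(0,1/\beta)$ and let $s(\tau)$ solve
\[
s_i'(\tau)=\E[\log p_i(X)\mid I=i],\qquad s(\tau_0)=0 .
\]
The right-hand side is smooth in $(\tau,s)$. Two applications of Jensen's inequality bound its absolute value by $-\log\P(I=i)\le-\E\log p_i(X)$, which grows at most linearly in $|s|$. So the solution exists for all $\tau\ge\tau_0$. Along it,
\[
\frac{\de}{\de\tau}F_{\tau,s(\tau)}(X)=\sum_ip_i(X)\bigl(s_i'-\log p_i(X)\bigr)=-\E[Y\mid X].
\]
We integrate up to $\tau=1/\beta$ and use the triangle inequality for $\norm\cdot_\psi$. Since $0\le F_{\tau_0,0}-f\le\tau_0\log M$, the claim follows for small $\tau_0$.
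\end{proof}

Next we pass from a sum of exponentials to a polytope with few facets.

\begin{lemma}\label{lem:sample}
Let $K\subset\R^d$ be a convex body with centroid at the origin and let $p\ge4d$. Let $\Lambda(x)=\sum_iw_ie^{p\ip{u_i}x}$ be a finite sum with $w_i>0$ and $u_i\in K^\circ\setminus\{0\}$. Let either $\nu=\vol_d$ and $\omega=\frac dp\vol_d(K)$, or let $\nu$ be a translate of $\gamma_d$ and $\omega=e^{-2d}$. There is a polytope $P$, possibly empty, defined by at most $(Cp/d)^{(d-1)/2}$ half-spaces, such that
\[
\nu(K\triangle P)\le3\int|e^{-\Lambda}-\one_K|\de\nu+3\omega .
\]
\end{lemma}

\begin{proof}
If $\Lambda>1$ on $K$, the empty set will do. So let $y\in K$ satisfy $\Lambda(y)\le1$, and put $\epsilon=d/p$.

Apply Theorem~\ref{thm:NNR} to the polar of $K$ with respect to its Santal\'o point. This gives a polytope $Q\supset K$ with at most $C^d\epsilon^{-(d-1)/2}$ facets, contained in a translate of $(1+2\epsilon)K$. As $\vol_d(Q\setminus K)\le2^{d+1}\epsilon\vol_d(K)$, in both cases
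\begin{equation}\label{eq:guard}
\exp(1-e^{2d})\,\nu(Q\setminus K)\le\omega .
\end{equation}
Consider the Poisson process of half-spaces $\{\ip{u_i}\cdot\le s\}$ in which, for each $i$, the levels $s\in\R$ have intensity $w_ipe^{ps}\de s$. The mean number of half-spaces excluding a point $x$ is $\Lambda(x)$. We retain those that do not contain the convex body $K'=Q\cap\{\Lambda\le e^{2d}\}$, and let $P$ be their intersection with $Q$.

For $x\in K'$ we have $\P(x\in P)=e^{-\Lambda(x)}$, and for $x\in K$ we have $\P(x\in P)\ge e^{-\Lambda(x)}$. If $x\in Q\setminus K'$, the segment $[y,x]$ contains a point $x'$ with $\Lambda(x')=e^{2d}$. A half-space containing $y$ but not $x'$ is retained and excludes $x$, so $\P(x\in P)\le\exp(1-e^{2d})$. By \eqref{eq:guard},
\[
\E\nu(K\triangle P)\le\int|e^{-\Lambda}-\one_K|\de\nu+\omega .
\]

It remains to count the retained half-spaces. By \eqref{eq:MP} and the usual packing argument, $K'$ is covered by $10^d$ translates of $K\cap-K$. Let $A$ be a full-dimensional intersection of $K'$ with one of them, so that $A-A\subset2K$. Theorem~\ref{thm:NNR}, applied about the centroid of $A$, gives a polytope between $A$ and $A+4\epsilon K$. Taking all their vertices, we obtain at most $C^d\epsilon^{-(d-1)/2}$ points $z_j\in K'+4\epsilon K$ whose convex hull contains $K'$. Every retained half-space excludes some $z_j$, and $\Lambda(z_j)\le e^{2d+4p\epsilon}=e^{6d}$. The mean number of retained half-spaces is thus at most $C^d\epsilon^{-(d-1)/2}$. By Markov's inequality, there is a realization in which neither this number nor the error exceeds three times its mean.
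\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:gauss}]
By approximation we may assume that $K$ is a polytope, and we move its centroid to the origin. In the Gaussian case we first intersect $K$ with $3\sqrt d\,\mathbb B^d$, which costs at most $e^{-2d}$. The Gaussian measure then has its centre at a point $z$ with $|z|\le3\sqrt d$.

Let $f$ be the gauge of $K$, let $F$ be given by Lemma~\ref{lem:flow} for a measure $\mu$ chosen below, and put $\Lambda_r(x)=e^{\beta(F(rx)-r)}$. This function has the form required in Lemma~\ref{lem:sample}, with $p=\beta r$. Let $\xi$ be independent of $X\sim\mu$, with $\P(\xi\le t)=\exp(-e^{-t})$. Then
\begin{equation}\label{eq:gumbel}
|e^{-\Lambda_r}-\one_K|(x/r)=\E\bigl|\one(F(x)+\xi/\beta\le r)-\one(f(x)\le r)\bigr|,
\end{equation}
and $D\coloneq f(X)-F(X)-\xi/\beta$ satisfies $\norm D_\psi\le C\sqrt d/\beta$.

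For the volume, take $\mu=e^{-f}/(d!\,\vol_d(K))$ and $E(r)=\vol_d(K)^{-1}\int|e^{-\Lambda_r}-\one_K|\de x$. By \eqref{eq:gumbel} and Fubini's theorem, for $\beta\ge C\sqrt d$,
\[
\int_0^\infty E(r)\frac{r^de^{-r}}{d!}\de r
=\E\int_0^\infty e^{f(X)-r}\,|e^{-\Lambda_r}-\one_K|(X/r)\de r
\le\E|e^D-1|\le\frac{C\sqrt d}\beta .
\]
By Chebyshev's inequality, the Gamma density on the left gives mass at least $1/4$ to $[d/2,3d]$. Hence $E(r)\le C\sqrt d/\beta$ for some $r$ in this interval. Lemma~\ref{lem:sample} yields a polytope with at most $(C\beta)^{(d-1)/2}$ facets and relative error at most $C\sqrt d/\beta$. We choose $\beta=cN^{2/(d-1)}$. If this is less than $C\sqrt d$, the trivial bound $\Delta_{N,d}\le1$ suffices.

In the Gaussian case, let $\mu$ be the Gaussian measure itself and $E(r)=\int|e^{-\Lambda_r}-\one_K|\de\mu$. For $1\le r\le1+1/(8\sqrt d)$ and $G=X-z$, expanding the square gives
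\[
\frac{r^{-d}\mu(X/r)}{\mu(X)}\le T\coloneq\exp\Bigl(\frac{\bigl||G|^2-d+\ip Gz\bigr|}{8\sqrt d}\Bigr),\qquad\norm T_2\le C .
\]
By \eqref{eq:gumbel}, the average of $E(r)$ over this interval is at most $8\sqrt d\,\E(T|D|)\le Cd/\beta$. We apply Lemma~\ref{lem:sample} with $\beta=cdN^{2/(d-1)}$, the case $\beta<4d$ being trivial. It remains to note that $e^{-2d}\le N^{-2/(d-1)}$.
\end{proof}

We turn to the lower bounds. From now on $n=d-1$ and $q(x)=|x|^2/2$ on $\R^n$. For a parameter $R\ge1$, we let $\mu$ be the centred Gaussian measure on $\R^n$ with covariance $(R^2/n)\mathrm{Id}$, and $X\sim\mu$. The $L^p$ norms of functions are taken with respect to $\mu$.

\begin{proposition}\label{prop:hard}
There is an absolute constant $\eta\in(0,1)$ such that, for all $n\ge1/\eta$ and $R\ge1$, some convex function $\phi\colon\R^n\to\R$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
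\item $\mu(|\phi-q|>t/\sqrt n)\le C/t+Ce^{-n}$ for all $t>0$.
\item $\mu(|f-\phi|>\eta/\sqrt n)>\eta$ for every maximum $f$ of at most $(\eta R)^n$ affine functions.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:gauss}]
In each fixed dimension they follow from Ludwig's formula \cite{Lud} for the ball, after intersecting $P$ with $[-2,2]^d$ in the Gaussian case. So let $n$ be large and $R\ge N^{1/n}/\eta$. By Proposition~\ref{prop:hard} there is an absolute constant $T$ such that
\[
\Omega_f\coloneq\bigl\{x:|x|\le2R,\ |\phi(x)-q(x)|\le T/\sqrt n,\ |f(x)-\phi(x)|>\eta/\sqrt n\bigr\}
\]
has $\mu(\Omega_f)\ge\eta/2$ for every maximum $f$ of at most $N$ affine functions. This includes the empty maximum $f=-\infty$.

For the Gaussian measure take $R=N^{1/n}/\eta$ and
\[
K=\Bigl\{\Bigl(\frac{\sqrt n}Rx,\,y\Bigr)\in\R^n\times\R:\ y\ge\frac{\sqrt n}{R^2}\Bigl(\phi(x)-\frac{R^2}2\Bigr)\Bigr\}.
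\]
The half-spaces of $P$ that bound $y$ from below define a set of the same form, with some $f$ in place of $\phi$. Each vertical fibre of $P$ is either empty or an interval whose lower end is given by $f$. Thus, over $x\in\Omega_f$, the set $K\triangle P$ contains an interval of length $\eta/R^2$ with one end on $\partial K$. Since $\sqrt nR^{-2}(q(X)-R^2/2)$ is centred with variance $1/2$, this end has $|y|\le C$ on a subset of $\Omega_f$ of measure at least $\eta/4$. Hence $\gamma_d(K\triangle P)\ge c/R^2$, as claimed.

For the volume take $R=\max\{N^{1/n}/\eta,n^{1/4}\}$ and put
\[
\Psi_0=1+2q/R^2,\qquad\Psi=1+2R^{-2}\max\{\phi,q-T/\sqrt n\}.
\]
Then $\Psi\ge(1-2T/n)\Psi_0$ everywhere, while on $\Omega_f$ we have $\Psi=1+2\phi/R^2\le(1+2T/n)\Psi_0\le6$. Let $K$ be the closure of $\{t(x,1):x\in\R^n,\ 0<t\le1/\Psi(x)\}$. It is a convex body, because $(x,t)\mapsto t\Psi(x/t)$ is convex, and
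\[
\vol_d(K)=\frac1d\int\Psi^{-d}\le\frac Cd\int\Psi_0^{-d}.
\]
The half-spaces of $P$ with the origin in their interior impose on $t(x,1)$ a condition of the form $t(1+2f(x)/R^2)\le1$. If $P$ meets the open ray through $(x,1)$, this condition determines the far end of the intersection. Let $h=\eta/(4\sqrt nR^2)\le1/n$. For $x\in\Omega_f$, the set $K\triangle P$ therefore contains either all points $t(x,1)$ with $t\Psi(x)\in(1-h,1)$ or all those with $t\Psi(x)\in(1,1+h)$. It follows that
\[
\frac{\vol_d(K\triangle P)}{\vol_d(K)}\ge c\,dh\,\nu(\Omega_f),\qquad\text{where }\nu\coloneq\Psi_0^{-d}\Big/\int\Psi_0^{-d}.
\]
With $s=|x|^2/R^2$, Stirling's formula gives
\[
\frac{\mu(x)}{\nu(x)}=\Bigl(\frac n2\Bigr)^{n/2}\frac{\Gamma(\frac n2+1)}{n!}\,e^{-ns/2}(1+s)^{n+1}\le C(1+s)\Bigl(\frac{1+s}2e^{(1-s)/2}\Bigr)^n\le C .
\]
So $\nu(\Omega_f)\ge c$ and $\delta_N(K)\ge c\sqrt n/R^2$, which is the required bound.
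\end{proof}

The function in Proposition~\ref{prop:hard} will be a random perturbation of $q$, whose Hessian decorrelates over distances of order one. The Hessian of a good approximant has to follow these changes. We shall see that this is impossible if the approximant has few pieces.

Let $g$ be the smooth centred Gaussian field on $\R^n$ with covariance $\frac1ne^{-|x-y|^2/2}$, and write $H_x=\nabla^2g(x)$. Call a point $x$ \emph{good} if the following conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $\norm{\nabla^kg(y)}\le C_0(1+|y-x|)$ for all $y\in\R^n$ and $0\le k\le4$.
\item\label{G2} For all integers $m\ge2$, all unit vectors $v$, and all $z,y_1,y_2$ with $|z-x|,|y_1|,|y_2|\le m^3$ and $|y_1|\ge m$,
\[
\frac1{2\pi}\int_0^{2\pi}|H_{z+y_1\cos t+y_2\sin t}(v,v)|\de t\le C_1(m^{-1/5}+n^{-1/2}).
\]
\end{enumerate}
In the appendix we choose the absolute constants $C_0,C_1\ge1$ so that each point is good with probability at least $1-2e^{-n}$. With $y=nx/R^2$, define
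\[
\mathcal D\coloneq\frac1\mu\sum_{j,k}\partial_j\partial_k(\mu\,\partial_j\partial_kg)=\Delta^2g-2\ip y{\nabla\Delta g}+H(y,y)-\frac n{R^2}\Delta g .
\]
The spectral measure of $g$ is $\gamma_n/n$. So at a fixed point $\mathcal D$ has variance at most $C(n^3+n|y|^2+|y|^4/n)$, while $\norm H_{\mathrm{HS}}^2$ has mean $n+2$ and bounded variance. By Fubini's theorem and Markov's inequality, for large $n$ we can fix a realization of $g$ such that
\begin{equation}\label{eq:g}
\mu(\text{not good})\le Ce^{-n},\quad\norm g_{16}\le\frac C{\sqrt n},\quad\norm{\mathcal D}_2\le Cn^{3/2},\quad\frac n2\le\E\norm{H_X}_{\mathrm{HS}}^2\le2n .
\end{equation}
From here on $g$ is deterministic.

Put $a=1/(8C_0)$ and $\phi_0=q+ag$. If $x$ is good, then \ref{G1} gives
\[
|g(y)-g(x)-\ip{\nabla g(x)}{y-x}|\le4C_0|y-x|^2\quad\text{for all }y,
\]
where we use $k=2$ if $|y-x|\le1$ and $k=0,1$ otherwise. So the tangent plane of $\phi_0$ at a good point lies below $\phi_0$. We define $\phi$ as the largest convex minorant of $\phi_0$. Then $\phi=\phi_0$ at all good points, and property (i) follows from \eqref{eq:g}.

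Let $\theta=a/8$ and, for a unit vector $v$, let $S_v=\{x\text{ good}:H_x(v,v)\ge\theta\}$. These sets occupy a small part of every large convex body.

\begin{lemma}\label{lem:S}
For every $\delta\in(0,1)$ there are $r,A\ge1$ and $\alpha>0$ such that the following holds for all $n\ge A$ and all unit vectors $v$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $G$ is a centred Gaussian vector with covariance $(r^2/k)\mathrm{Id}$ in a subspace of dimension $k\ge1$, then $\P(z+G\in S_v)\le\delta e^{-\alpha k}$ for all $z\in\R^n$.
\item If $K\subset\R^n$ is a convex body with $\vol_n(K)\ge A^n\kappa_n$, then $\vol_n(K\cap S_v)\le2\delta\vol_n(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=m^2$, $\zeta=\theta/(4C_0)$ and $S'=S_v+\zeta\mathbb B^n$. By \ref{G1}, $H(v,v)\ge\theta/2$ on $S'$. If $S_v$ has no point within distance $m^3$ of $z$, then $\P(z+G\in S')\le\P(|G|\ge m^3-1)\le C/m^2$. Otherwise we apply \ref{G2} at such a point, taking for $y_1,y_2$ two independent copies of $G$. They are admissible with probability at least $1-C/m$, and $y_1\cos t+y_2\sin t$ has the law of $G$. In both cases
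\[
\P(z+G\in S')\le C(m^{-1/5}+n^{-1/2})\le\delta^2/2
\]
if $m$ and $n$ are large in terms of $\delta$. By \eqref{eq:conc} we then also have $\P(z+G\in S_v)\le2e^{-k\zeta^2/(4r^2)}$. The geometric mean of the two bounds gives (a), with $\alpha=\zeta^2/(8r^2)$.

For (b), translate $K$ and $S_v$ so that $K$ has its centroid at the origin. Let $\mathcal E$ be the ellipsoid of Theorem~\ref{thm:Pisier} for $K\cap-K$. For $t\ge1$,
\[
\vol_n(K+t^{-2}\mathcal E)\le e^{Cn/t}\vol_n(K+t^{-1}K)\le e^{(C+1)n/t}\vol_n(K).
\]
By \eqref{eq:MP}, the semi-axes $a_1\ge\dots\ge a_n$ of $\mathcal E$ have geometric mean at least $cA$. Since $\prod_k(n/k)\le e^n$, there is an index $k$ with $a_k\ge cA(n/k)^2$. Take $t=(C+1)n/(\alpha k)$. If $A$ is large in terms of $\delta$, then $t^{-2}\mathcal E$ contains a centred $k$-dimensional ball $D$ of radius $2r$, and so $\vol_n(K+D)\le e^{\alpha k}\vol_n(K)$. Let $G$ be as in (a), in the span of $D$. As $\P(G\in D)\ge3/4$,
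\[
\tfrac34\vol_n(K\cap S_v)\le\int_{\R^n}\P(z+G\in K\cap S_v,\ G\in D)\de z\le\delta e^{-\alpha k}\vol_n(K+D)\le\delta\vol_n(K).\qedhere
\]
\end{proof}

The next lemma turns closeness in probability into a one-sided moment bound.

\begin{lemma}\label{lem:trim}
Let $f=\max_{i\le N}\ell_i$ satisfy $\mu(|f-\phi|>h)\le\eta<1/3$. By discarding some of the affine functions $\ell_i$ and lowering the others, one obtains a maximum $f_1$ with $\mu(|f_1-\phi|>3h)\le3\eta$ and $\norm{(f_1-\phi)_+}_{16}\le Ch$.
\end{lemma}

\begin{proof}
We may assume that the $\ell_i$ have distinct gradients. Let $\Phi$ be the distribution function of the triangular density on $[-1,1]$. For $s\in[-\infty,0]^N$ put
\[
y=\bigl(\max_i(\ell_i+s_i)-\phi\bigr)/h,\qquad J(s)=\int\bigl(1-\Phi(y+2)+3\Phi(y-2)\bigr)\de\mu .
\]
Among the minimizers of the continuous function $J$, choose one with least $\sum_ie^{s_i}$, and let $f_1=\max_i(\ell_i+s_i)$. Then $\mu(|y|\ge3)\le J(s)\le J(0)\le3\eta$.

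Fix $i$ with $s_i>-\infty$, let $\Omega_i$ be the convex set on which $f_1=\ell_i+s_i$, and put $S(t)=\int_{\Omega_i}\Phi(y-t)\de\mu$. As $y$ is concave on $\Omega_i$, Pr\'ekopa's theorem shows that the non-increasing $C^1$ function $S$ is log-concave. The condition $\partial J/\partial s_i\le0$ reads $3|S'(2)|\le|S'(-2)|$.

Suppose that $S(2)>0$. If $S'(2)=0$, then $S$ is constant on $(-\infty,2]$, so $y\ge3$ on $\Omega_i$. Lowering $s_i$ by $h$ would then not increase $J$, contrary to our choice. Hence $S'(2)\ne0$, and
\[
\frac{|S'(2)|}{S(2)}\ge\frac{|S'(-2)|}{S(-2)}\ge\frac{3|S'(2)|}{S(-2)}
\]
gives $S(2)\le S(-2)/3$. By log-concavity, $S(t)\le3^{-t/4}\mu(\Omega_i)$ for $t\ge2$. This also holds if $S(2)=0$. Summing over $i$, we get $\mu(y\ge t+1)\le3^{-t/4}$ for $t\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Suppose that (ii) fails for every $\eta$. Then there is a sequence of examples with $\eta\to0$ and $n\to\infty$, in which a maximum $f$ of $N\le(\eta R)^n$ affine functions satisfies $\mu(|f-\phi|>\eta/\sqrt n)\le\eta$. In particular $R\to\infty$. We fix a large number $b$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence and may depend on $b$.

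Lemma~\ref{lem:trim} and \eqref{eq:g} give a maximum $f_1$ of at most $N$ affine functions with
\begin{equation}\label{eq:f1}
\sqrt n\,(f_1-\phi_0)(X)\to0\text{ in probability},\qquad\sqrt n\,\norm{(f_1-\phi_0)_+}_{16}\to0 .
\end{equation}
We may assume that each of these affine functions $\ell$ satisfies
\begin{equation}\label{eq:zero}
\ell(0)\ge-9R^2 .
\end{equation}
To see this, let $X'=(1+n^{-1/2})X$, whose density with respect to $\mu$ is bounded in $L^2$. With probability $1-o(1)$ we have $|X|\le2R$, and $|f_1-q|\le R^2/\sqrt n$ at both $X$ and $X'$. The function $\ell$ that is maximal at $X$ then has $\ell(X)-\ell(0)\le\sqrt n(f_1(X')-f_1(X))\le8R^2$, so it satisfies \eqref{eq:zero}. Discarding the functions that violate \eqref{eq:zero} therefore preserves \eqref{eq:f1}.

Let $\beta=bn$, let $F_1$ be obtained from $f_1$ by Lemma~\ref{lem:flow}, and define $F$ by
\[
e^{\beta F(x)}=e^{\beta F_1(x)}+e^{\beta(q(x)-b/\sqrt n)}=\int e^{\beta\ip ux}\sigma(\de u).
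\]
Here $\sigma$ consists of at most $N$ atoms and a multiple of the Gaussian measure with covariance $\beta^{-1}\mathrm{Id}$. The function $F$ is within $|F_1-f_1|+1/\beta$ of $\max\{f_1,q-b/\sqrt n\}$, and $\norm{F_1-f_1}_{16}\le C/(b\sqrt n)$. This maximum exceeds $\phi_0$ by at most $(f_1-\phi_0)_++\sqrt n\,g^2/b$, and falls short of it by at most $\min\{(\phi_0-f_1)_+,|g|+b/\sqrt n\}$. Hence, by \eqref{eq:g} and \eqref{eq:f1},
\begin{equation}\label{eq:F}
\sqrt n\,\norm{F-\phi_0}_2\le C/b+o(1),\qquad\norm{F-q}_{16}=O(n^{-1/2}).
\end{equation}

Given $X=x$, let $U,U'$ be independent with law $\sigma_x(\de u)=e^{\beta(\ip ux-F(x))}\sigma(\de u)$, and put $V=U-U'$. Then
\[
\nabla^2F(X)=\tfrac\beta2\E[VV^{\mathsf T}\mid X].
\]
The Gaussian part of $\sigma_x$ is centred at $x$, has covariance $\beta^{-1}\mathrm{Id}$, and has mass at most $e^{\beta(q(x)-b/\sqrt n-F_1(x))}$. So Chebyshev's inequality gives
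\begin{equation}\label{eq:atom}
\P(U\text{ is not an atom of }\sigma)\le\mu\Bigl(F_1<q-\frac b{2\sqrt n}\Bigr)+o(1)\le\frac C{b^2}+o(1).
\end{equation}

We now integrate by parts, all functions involved having polynomial growth. For such $h$,
\[
|\E\Delta h(X)|=\frac n{R^2}\Bigl|\E h(X)\Bigl(\frac{n|X|^2}{R^2}-n\Bigr)\Bigr|\le\frac{2n^{3/2}}{R^2}\norm h_2 .
\]
Thus $\E\Delta g(X)=o(n)$ and $\E\Delta F(X)=n+o(n)$. Moreover,
\[
\E\ip{\nabla^2F(X)}{H_X}=\E\Delta g(X)+a\E\norm{H_X}_{\mathrm{HS}}^2+\E\bigl((F-\phi_0)\mathcal D\bigr)(X).
\]
Dividing by $n$ and using \eqref{eq:g} and \eqref{eq:F}, we obtain
\begin{equation}\label{eq:key}
\frac b2\E|V|^2=1+o(1),\qquad\frac b2\E H_X(V,V)\ge\frac a2-\frac Cb-o(1).
\end{equation}

We also need a crude moment bound. For $y=\pm e_j/\sqrt n$,
\[
\E\bigl[e^{\beta\ip{U-X}y}\mid X\bigr]=e^{\beta D},\qquad D=(F-q)(X+y)-(F-q)(X)+\tfrac1{2n}.
\]
So $\ip{U-X}y$ exceeds $D+t/\beta$ with probability at most $e^{-t}$. The density of $X+y$ with respect to $\mu$ is bounded in $L^2$, so $\norm D_8=O(n^{-1/2})$ by \eqref{eq:F}. Hence each coordinate of $U-X$ is bounded in $L^8$, and $\norm{|V|^2}_4=O(n)$. By H\"older's inequality and \eqref{eq:g}, an event of probability $O(n^{-8})$ contributes only $O(\sqrt n\cdot n\cdot n^{-2})=o(1)$ to $\E H_X(V,V)$.

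Consider the event
\[
\mathcal A=\{X\text{ is good and }H_X(V,V)>2\theta|V|^2\}.
\]
Lemmas~\ref{lem:short} and~\ref{lem:long} below show that $\P(\mathcal A)\le C/b^2+o(1)$ and that $\P(\mathcal A,|V|>L)=O(n^{-8})$ for an absolute constant $L$. Since $\norm{H_x}\le C_0$ at good points,
\[
\frac b2\E H_X(V,V)\le2\theta\cdot\frac b2\E|V|^2+\frac b2C_0L^2\,\P(\mathcal A)+o(1)\le\frac a4+\frac Cb+o(1).
\]
For large $b$ this contradicts \eqref{eq:key}.
\end{proof}

In the two remaining lemmas we keep the setting of this proof. The conditional densities of $X$ given $U=u$, and given $(U,U')=(u,u')$, are
\[
\rho_u\propto\mu\,e^{\beta(\ip u\cdot-F)},\qquad\rho_{u,u'}\propto\mu\,e^{\beta(\ip{u+u'}\cdot-2F)}.
\]
Both are log-concave.

\begin{lemma}\label{lem:short}
We have $\P(\mathcal A)\le C/b^2+o(1)$.
\end{lemma}

\begin{proof}
Let $\E_u$ denote expectation given $U=u$, and let $z=\E_uX$. Under this conditioning, the mutual information of $X$ and $U'$ is at most the mean relative entropy of $\sigma_X$ with respect to $\sigma_z$. This mean equals
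\[
\beta\E_u\bigl[F(z)-F(X)+\ip{\nabla F(X)}{X-z}\bigr]\le\beta\E_u\ip{\nabla F(X)}{X-z}=n-\frac n{R^2}\E_u|X-z|^2,
\]
by Jensen's inequality and an integration by parts. So $\iota=\log(\rho_{U,U'}(X)/\rho_U(X))$ satisfies $\E\iota\le n$. Since $\E e^{-\iota}=1$, we get $\E\iota_+\le2n$.

Fix $\delta\in(0,1)$. By \eqref{eq:atom}, Markov's inequality and \eqref{eq:mode}, the following hold outside an event of probability $C/b^2+\delta+o(1)$: the vector $U$ is an atom of its own law with mass at least $e^{-n}/N$, we have $\iota\le2n/\delta$, and $\sup\rho_{U,U'}\le e^{3n}\rho_{U,U'}(X)$. Together they imply
\begin{equation}\label{eq:sup}
\kappa_n\sup\rho_{U,U'}\le e^{(4+2/\delta)n}N\kappa_n\sup\mu\le(e^{5+2/\delta}\eta)^n,
\end{equation}
because $\kappa_n\sup\mu\le(\sqrt e/R)^n$.

Given $(X,U,U')$, let $T$ be uniform on $[0,\rho_{U,U'}(X)]$ and let $K=\{\rho_{U,U'}\ge T\}$. Take $A$ from Lemma~\ref{lem:S}. Given $(U,U')$, the probability that $\vol_n(K)<A^n\kappa_n$ is at most $A^n\kappa_n\sup\rho_{U,U'}$, which is $o(1)$ under \eqref{eq:sup}. Given $(U,U',T)$, the point $X$ is uniform in the convex body $K$, and $\mathcal A$ implies $X\in S_{V/|V|}$. Lemma~\ref{lem:S}(b) now gives $\P(\mathcal A)\le C/b^2+3\delta+o(1)$, and $\delta$ is arbitrary.
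\end{proof}

\begin{lemma}\label{lem:long}
There is an absolute constant $L$ such that $\P(\mathcal A,|V|>L)=O(n^{-8})$.
\end{lemma}

\begin{proof}
Let $r,\alpha$ be the absolute constants given by Lemma~\ref{lem:S} for $\delta=1/2$. Put $\lambda=1-r^2/R^2$, and let $W$ be an independent centred Gaussian vector with covariance $(\lambda r^2/n)\mathrm{Id}$. The vectors $Z=\lambda X+W$ and $Z'=\lambda X-W$ have the same law. Given $Z=z$, the point $X$ is distributed as $z+G$, where $G$ is centred Gaussian with covariance $(r^2/n)\mathrm{Id}$.

Let $B=2R\,\mathbb B^n$. For $u\in\R^n$, let $\ell_u$ be the largest affine function with gradient $u$ that is at most $F$ on $B$. Call $z$ \emph{regular} if $z+G\in B\cap\{F\le q+1\}$ with probability at least $0.9$. By \eqref{eq:F}, both $Z$ and $Z'$ are regular with probability $1-O(n^{-8})$.

Let $z$ be regular. With probability at least $0.7$, both points $z\pm G$ lie in $B\cap\{F\le q+1\}$ and $|G|^2\le2r^2$. In that case
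\begin{equation}\label{eq:regular}
\ell_u(z)+|\ip{u-z}G|\le q(z)+r^2+1\qquad\text{for all }u .
\end{equation}
Define $\mathcal U_z=\{u:\ell_u(z)\ge q(z)-40r^2\}$. By \eqref{eq:regular}, the seminorm $\sup_{u\in\mathcal U_z}|\ip{u-z}G|$ of $G$ has median at most $42r^2$, hence mean at most $Cr^2$. By Sudakov's inequality, $\mathcal U_z$ is covered by $e^{\alpha n/4}$ balls whose radius $s$ is an absolute constant.

Take $L=8C_0s/\theta$. There is then a set of at most $e^{\alpha n/2}$ unit vectors which approximates, to within $4s/L=\theta/(2C_0)$, the direction of every $u-u'$ with $u,u'\in\mathcal U_z$ and $|u-u'|>L$. If $\mathcal A$ occurs with $U,U'\in\mathcal U_z$ and $|V|>L$, then $X\in S_v$ for one of these vectors $v$. By Lemma~\ref{lem:S}(a) with $k=n$,
\[
\P\bigl(\mathcal A,\ |V|>L,\ Z\text{ regular},\ U,U'\in\mathcal U_Z\bigr)\le e^{-\alpha n/2}.
\]

It remains to show that $U\in\mathcal U_Z$ with probability $1-O(n^{-8})$, since the same then holds for $U'$. Each of the following estimates holds with this probability.

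The function $\ell_u$ touches $F$ at a point of $B$, where $\mu\ge e^{-2n}\sup\mu$. So \eqref{eq:mode}, applied to $\rho_U$, gives $\beta(F-\ell_U)(X)\le5n$. With \eqref{eq:F} this yields $\ell_U(X)\ge q(X)-6$.

Next, $|X|\le2R$ and $\ip UX\le12R^2$. Indeed, if $U$ is an atom, then $\ip UX\le f_1(X)+9R^2\le q(X)+1+9R^2$ by \eqref{eq:zero}, \eqref{eq:f1} and \eqref{eq:g}. Otherwise $U-X$ is Gaussian with covariance $\beta^{-1}\mathrm{Id}$, and $|U-X|\le2$. It follows that $\ell_U(\lambda X)\ge q(X)-6-12r^2$.

Finally, $q(Z)+q(Z')=\lambda^2|X|^2+|W|^2\le2q(X)+2r^2$, and $\ell_U(Z')\le q(Z')+r^2+1$ by \eqref{eq:regular}. Therefore
\[
\ell_U(Z)=2\ell_U(\lambda X)-\ell_U(Z')\ge q(Z)-13-27r^2\ge q(Z)-40r^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The first claim is immediate from Theorem~\ref{thm:main}. For small fixed $\epsilon$, that theorem places the least $N$ with $\Delta_{N,d}\le\epsilon$ between $(c\sqrt d/\epsilon)^{(d-1)/2}$ and $(C\sqrt d/\epsilon)^{(d-1)/2}$. For large $d$, Theorem~\ref{thm:gauss} places its Gaussian counterpart between $(c/\epsilon)^{(d-1)/2}$ and $(C/\epsilon)^{(d-1)/2}$.
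\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
For $N\ge d^{d/4}$, Theorem~\ref{thm:main} gives $\Delta_{N,d}\ge c\sqrt d\,N^{-2/(d-1)}$. Compare this with the upper bound in \eqref{eq:ball}.
\end{proof}

\section*{Appendix: Most points are good}
Here $g$ is again the Gaussian field with covariance $\frac1ne^{-|x-y|^2/2}$.

\begin{lemma}
There are absolute constants $C_0,C_1$ such that each $x\in\R^n$ satisfies \ref{G1} and \ref{G2} with probability at least $1-2e^{-n}$.
\end{lemma}

\begin{proof}
Let $k\le4$ and consider the process $\nabla^kg(y)(v_1,\dots,v_k)$, where $y$ ranges over a unit ball and the $v_i$ over the unit sphere. Its variance is at most $C/n$, and it is $C/\sqrt n$-Lipschitz as a map into $L^2$. By Dudley's inequality its supremum has mean at most $C$. The ball of radius $j\in\mathbb N$ about $x$ is covered by $(3j)^n$ unit balls. By Borell's inequality, for large $C_0$ the supremum of $\norm{\nabla^kg}$ over this ball exceeds $C_0j$ with probability at most $(3j)^ne^{-cC_0^2j^2n}$. Summing over $j$ and $k$ shows that \ref{G1} fails with probability at most $e^{-n}$.

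Now fix $m$ and admissible $v,z,y_1,y_2$. Put $y(t)=z+y_1\cos t+y_2\sin t$ and let $Y$ be the left-hand side in \ref{G2}. It is a seminorm of $g$, with mean at most $\sqrt{3/n}$. The covariance of $H_y(v,v)$ and $H_{y'}(v,v)$ is at most $\frac Cne^{-|y-y'|^2/4}$ in absolute value. Projecting on the direction of $y_1$ shows that, for some $t_0$,
\[
|y(t)-y(t')|\ge m\,|\cos(t-t_0)-\cos(t'-t_0)| .
\]
For every $u\in\R$, the set of $t\in[0,2\pi]$ with $|\cos t-u|\le h$ has measure at most $C\sqrt h$. Consequently, for every function $w$ with $|w|\le1$,
\[
\operatorname{Var}\Bigl(\int_0^{2\pi}w(t)H_{y(t)}(v,v)\de t\Bigr)\le\frac C{n\sqrt m}.
\]
Borell's inequality gives $\P(Y>\sqrt{3/n}+Tm^{-1/5})\le\exp(-cT^2nm^{1/10})$ for all $T>0$.

The admissible parameters have an $m^{-4}$-net with at most $m^{Cn}$ points. If $T$ is a large absolute constant, then with probability at least $1-e^{-n}$ we have $Y\le\sqrt{3/n}+Tm^{-1/5}$ on these nets, for all $m\ge2$ simultaneously. Under \ref{G1}, $Y$ is a $Cm^3$-Lipschitz function of the parameters. Passing from the net to all parameters therefore costs at most $C/m$, and \ref{G2} follows.
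\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} S.~Bobkov and M.~Madiman. Concentration of the information in data with log-concave distributions. \emph{Ann. Probab.}, 39:1528--1543, 2011.
\bibitem{BKT} G.~Bonnet, Z.~Kabluchko, and N.~Turchi. Phase transition for the volume of high-dimensional random polytopes. \emph{Random Structures Algorithms}, 58:648--663, 2021.
\bibitem{BI} E.~M. Bronshtein and L.~D. Ivanov. The approximation of convex sets by polyhedra. \emph{Siberian Math. J.}, 16:852--853, 1975.
\bibitem{DNS} A.~De, S.~Nadimpalli, and R.~A. Servedio. Gaussian approximation of convex sets by intersections of halfspaces. In \emph{Proceedings of FOCS}, 2024.
\bibitem{Dud} R.~M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory}, 10:227--236, 1974.
\bibitem{GMR} Y.~Gordon, M.~Meyer, and S.~Reisner. Constructing a polytope to approximate a convex body. \emph{Geom. Dedicata}, 57:217--222, 1995.
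\bibitem{GHK} Y.~Gorodzha, S.~Hoehner, and G.~Kur. Approximating the Euclidean ball by polytopes: surprising rates in high dimensions. arXiv:2610.34651, 2026.
\bibitem{HK} S.~Hoehner and G.~Kur. A concentration inequality for random polytopes, Dirichlet--Voronoi tiling numbers and the geometric balls and bins problem. arXiv:1801.00167.
\bibitem{Kur} G.~Kur. Approximation of the Euclidean ball by polytopes with a restricted number of facets. \emph{Studia Math.}, 251:111--133, 2020.
\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Lud} M.~Ludwig. Asymptotic approximation of smooth convex bodies by general polytopes. \emph{Mathematika}, 46:103--125, 1999.
\bibitem{LSW} M.~Ludwig, C.~Sch\"utt, and E.~Werner. Approximation of the Euclidean ball by polytopes. \emph{Studia Math.}, 173:1--18, 2006.
\bibitem{Mac} A.~M. Macbeath. An extremal property of the hypersphere. \emph{Proc. Cambridge Philos. Soc.}, 47:245--247, 1951.
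\bibitem{Mau} B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.}, 1:188--197, 1991.
\bibitem{MP} V.~D. Milman and A.~Pajor. Entropy and asymptotic geometry of non-symmetric convex bodies. \emph{Adv. Math.}, 152:314--335, 2000.
\bibitem{NNR} M.~Nasz\'odi, F.~Nazarov, and D.~Ryabogin. Fine approximation of convex bodies by polytopes. \emph{Amer. J. Math.}, 142:809--820, 2020.
\bibitem{Naz} F.~Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, pages 169--187. Springer, 2003.
\bibitem{Pis} G.~Pisier. \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press, 1989.
\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.
\end{thebibliography}

\end{document}
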